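\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\PrePer}{\operatorname{PrePer}}

\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{conj}{Conjecture}

\begin{document}

\title[Uniform Boundedness in Families]{Uniform Boundedness\\
of Rational Preperiodic Points:\\
Families of Large Dimension\\
and Families with Rotational Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally, over each fixed number field, that the number of rational preperiodic points is uniformly bounded in two kinds of families of maps of $\PP^1$.
The first kind gives, for every $d\ge4$, a rationally parameterized family of dimension $d-3$ in the $(2d-2)$-dimensional moduli space of maps of degree~$d$.
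The second kind consists of polynomials in $z^m$ with $m\ge3$.
In degree at least~$4$, it includes all the families $g(z^m)+t$ and all of Ingram's weighted homogeneous families $F(z^m,t)$ with $F$ squarefree.
If moreover $\deg F\ge2$, then for all but finitely many $t$ the only rational preperiodic point of $F(z^m,t)$ is~$\infty$.
The proofs use a descent which sends cycles of every length to rational points on a single curve.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Let $K$ be a number field, let $f\in K(z)$ have degree $d\ge2$, and write $f^n$ for the $n$th iterate of $f$.
A point $x\in\PP^1(K)$ is {\em periodic} if $f^n(x)=x$ for some $n\ge1$.
It is {\em preperiodic} if $f^L(x)$ is periodic for some $L\ge0$, and the least such $L$ is its {\em preperiod}.
The set $\PrePer(f,K)$ of these points is finite, by a theorem of Northcott~\cite{northcott}.
Morton and Silverman~\cite{ms94} predicted that its size is bounded in terms of $d$ and $[K:\Q]$.
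Even the following weaker form of their conjecture is open for every $K$ and~$d$.

\begin{conj}
\label{ubc}
There is a constant $B(K,d)$ such that $\#\PrePer(f,K)\le B(K,d)$ for all $f\in K(z)$ of degree~$d$.
\end{conj}

It is natural to try one family at a time.
By a {\em family} we mean a map $f_u$ of degree $d$ depending algebraically on a point $u$ of a nonempty open subset $U$ of an affine space over a number field $K_0$.
Call it {\em uniformly bounded} if, for every number field $K\supseteq K_0$, the number $\#\PrePer(f_u,K)$ is bounded as $u$ ranges over $U(K)$.
Its {\em number of moduli} is the dimension of the image of $U$ in the space $M_d$ of conjugacy classes of maps of degree~$d$.
The space $M_d$ itself has dimension $2d-2$.

The general bounds of~\cite{ms94} and~\cite{benedetto} grow with the number of primes of bad reduction, and Looper's proofs of Conjecture~\ref{ubc} for polynomials (\cite{looper1},~\cite{looper2}) assume the $abc$ conjecture or a generalization of it.
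Few families are known unconditionally to be uniformly bounded.
Twists of a single map were treated by Levy, Manes, and Thompson~\cite{lmt}, and Latt\`es families are covered by Merel's theorem~\cite{merel}.
Ingram~\cite{ingram} studied the weighted homogeneous polynomials $F(z^m,t)$, where $m\ge2$ and $F(X,Y)$ is a binary form divisible by neither $X$ nor~$Y$.
He obtained a uniform bound after replacing $t$ by a rational function with sufficiently many poles of order prime to~$m$.
Most recently, Zhang~\cite{zhang} bounded the rational periodic points of $z^d+t$ for $d\ge4$, and for $d=3$ over fields not containing $\sqrt{-3}$; the bound for preperiodic points then follows from work of Doyle and Poonen~\cite{dp}.
Each of these families has at most one modulus, and we know of no earlier example with more.

Our first aim is to show that a uniformly bounded family can have about half the dimension of $M_d$.
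For every $d\ge4$ we give one with $d-3$ moduli (Corollary~\ref{large}).
It comes from a statement in which the degree plays no role.
If $Q\in K[z]$ is squarefree of even degree at least~$6$ and $Q(0)\ne0$, then the $K$-rational periodic points of {\em all} the maps
	$$z\,Q(z)\,h(z)^2,\qquad h\in K(z)^\ast,$$
lie in one finite set (Theorem~\ref{powerperiodic}).

Our second aim is to remove the substitution from Ingram's theorem when $m\ge3$.
We do this for every squarefree $F$, except when the polynomials are cubic, and for forms with repeated factors under a numerical condition on the multiplicities.
The same argument applies to $g(z^m)+t$ for an arbitrary polynomial~$g$.
In most of the weighted homogeneous cases we also describe the preperiodic points for all but finitely many~$t$ (Theorem~\ref{sympreperiodic} and Corollary~\ref{examples}).
For $z^d+t$ itself the uniform bound is Zhang's, and we claim no novelty for either the result or the method in that case.

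The difficulty is that each period has its own parameter variety, so that Faltings' theorem~\cite{faltings1}, applied to these varieties one by one, says nothing uniform.
We attach to each periodic point some numbers whose valuations, outside a fixed finite set of places, are divisible by a fixed integer~$e$.
Extracting $e$th roots then gives a point on a curve which depends neither on the period nor on the map.
This last step is the descent of Darmon and Granville~\cite{dg}.
Ingram applied it to the parameter, and we apply it to the points of the orbit.
For the first kind of family, the divisibility comes from the persistence of prime factors along an orbit when $0$ is fixed, a phenomenon familiar from the study of primitive divisors~\cite{is}.
For the second kind it comes from dynamical units (\cite{ms95},~\cite{benedettounits}) at the good primes and from a computation of distances at the bad ones.
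As in~\cite{dp}, preperiods are then bounded by showing that certain curves have genus at least~$2$.
In two borderline cases the descent leads only to an elliptic curve; these are postponed to Section~\ref{surface}.

We do not prove Conjecture~\ref{ubc} for any $d$, and we obtain nothing for $z^2+t$ or $z^3+t$.
Our bounds depend on $K$, and not just on its degree.
The finite exceptional sets come from Faltings' theorems, so the proofs do not determine them, although Corollary~\ref{explicit} gives one case in which everything is explicit.

\section{Periodic Points}
\label{periodic}

All places in this paper are nonarchimedean, and their valuations are normalized to have value group~$\Z$.
For a finite set $S$ of places of $K$ and an integer $e\ge2$, let
	$$K(S,e)=\{\,x\in K^\ast : e\mid v(x)\text{ for all }v\notin S\,\}.$$
The group $K(S,e)/K^{\ast e}$ is finite, by the finiteness of the class group and the $S$-unit theorem.
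Hence the $e$th roots of all the elements of $K(S,e)$ generate a finite extension $K'$ of~$K$.
We will use the descent of~\cite{dg} in the following form.

\begin{prop}
\label{descent}
Let $B\subset K$ have $r\ge2$ elements, and let $\Lambda$ be the set of $x\in K\setminus B$ such that $(x-b)/(x-b')\in K(S,e)$ for all $b,b'\in B$.
Then there are a smooth projective geometrically integral curve $C$ over $K'$, with $C(K')\neq\emptyset$, and a finite morphism $u:C\to\PP^1$ such that
\begin{enumerate}
\item $u$ has ramification index $e$ at every point above $B$ and is unramified elsewhere;
\item $\Lambda\subseteq u(C(K'))$.
\end{enumerate}
If $(r-2)(e-1)=2$, then $C$ has genus~$1$.
If $(r-2)(e-1)>2$, then $\Lambda$ is finite.
\end{prop}

\begin{proof}
Fix $b_0\in B$, and adjoin to $K'(u)$ an $e$th root of $(u-b)/(u-b_0)$ for each $b\in B\setminus\{b_0\}$.
The divisors of these functions show that they are independent modulo $e$th powers in $\Kbar(u)$.
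So we obtain the function field of a geometrically integral curve $C$, and Kummer theory gives~(1).
At a point of $\Lambda\cup\{\infty\}$, each of the functions takes a value which is a nonzero $e$th power in $K'$, so the fiber contains a $K'$-point.
By the Riemann--Hurwitz formula, the genus $g_C$ satisfies
	$$2g_C-2=\frac{\deg u}{e}\bigl((r-2)(e-1)-2\bigr).$$
The last assertion follows from Faltings' theorem~\cite{faltings1} that a curve of genus at least~$2$ has finitely many points over any number field.
\end{proof}

We now describe the first kind of family.
Fix $e\ge2$ and a rational function
	$$R(z)=\gamma z^j\prod_{i=1}^r(z-a_i)^{k_i}\in K(z)^\ast,$$
where the $a_i\in\Kbar^\ast$ are distinct and the exponents are integers of either sign.
Put $j'=j+k_1+\dots+k_r$, and assume that
\begin{equation}
\label{Rhyp}
	j,j',k_1,\dots,k_r\text{ are prime to }e,\qquad (r-2)(e-1)>2.
\end{equation}
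Let $\calF$ be the set of all maps $R(z)h(z)^e$ with $h\in K(z)^\ast$.

\begin{theorem}
\label{powerperiodic}
There is a finite subset of $\PP^1(K)$ which contains every $K$-rational periodic point of every $f\in\calF$.
\end{theorem}

\begin{proof}
Let $K_1=K(a_1,\dots,a_r)$.
In this proof $v$ denotes a place of $K_1$.
Let $S$ be a finite set of places outside which $\gamma$, the $a_i$, and the differences $a_i-a_l$ with $i\neq l$ are units.
For $v\notin S$ and $x\in K^\ast\setminus\{a_1,\dots,a_r\}$ we have
\begin{equation}
\label{vR}
	v(R(x))=\begin{cases}
		j\,v(x) & \text{if } v(x)>0,\\
		j'\,v(x) & \text{if } v(x)<0,\\
		\sum_i k_i\,v(x-a_i) & \text{if } v(x)=0,
	\end{cases}
\end{equation}
and the last sum has at most one nonzero term.

For a finite set $T\supseteq S$, let $\Omega(T)$ be the set of $x\in K^\ast\setminus\{a_1,\dots,a_r\}$ such that $e\mid v(R(x))$ for every $v\notin T$ with $v(x)=0$.
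Let $x\in\Omega(T)$ and $v\notin T$.
If $v(x)\ne0$, the numbers $v(x-a_i)$ are all equal.
If $v(x)=0$, they are all divisible by~$e$, by~\eqref{Rhyp} and~\eqref{vR}.
Thus every ratio $(x-a_i)/(x-a_l)$ lies in $K_1(T,e)$, and $\Omega(T)$ is finite by Proposition~\ref{descent}.

Now let $f=Rh^e\in\calF$.
The order of $f$ at each of $0,\infty,a_1,\dots,a_r$ is prime to $e$, and so is nonzero.
Therefore $f$ maps $\{0,\infty\}$ into itself, and if $x$ and $f(x)$ both lie in $K^\ast$, then so do $R(x)$ and $h(x)$.
For such $x$ we have $v(f(x))\equiv v(R(x))\pmod e$.
If $v\notin S$ and $e\nmid v(x)$, then one of the first two cases of~\eqref{vR} applies, and $e\nmid v(f(x))$.
Hence, for $v\notin S$ and $x,f(x)\in K^\ast$,
\begin{equation}
\label{backward}
	e\mid v(f(x))\quad\Longrightarrow\quad e\mid v(x)\ \text{ and }\ e\mid v(R(x)).
\end{equation}
This holds whether or not $f$ has good reduction at~$v$.

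Suppose that $x\in K^\ast$ and $f^n(x)=x$.
The whole cycle lies in $K^\ast$.
If $v\notin S$ and $v(x)=0$, then we may apply~\eqref{backward} to $f^{n-1}(x),\dots,f(x),x$ in turn, and we find that $e\mid v(R(x))$.
So all the periodic points lie in $\Omega(S)\cup\{0,\infty\}$.
\end{proof}

Some result of the strength of Faltings' theorem is needed here: if $R(x)/x=y^e$ with $x,y\in K^\ast$, then $x$ is a fixed point of $R(z)/y^e$.
When the rational points of the relevant curve are known, the theorem becomes explicit.

\begin{cor}
\label{explicit}
Let $Q(z)=z^6-2z^4+2z^3+5z^2+2z+1$.
For every $h\in\Q(z)^\ast$, the rational periodic points of $zQ(z)h(z)^2$ lie in $\{0,1,-1,\infty\}$ and have period at most~$2$.
\end{cor}

\begin{proof}
Take $e=2$ and $R=zQ$.
Since $Q\in\Z[z]$ is monic with constant term~$1$, the first two cases of~\eqref{vR} hold at every prime, and hence so does~\eqref{backward}.
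Let $x\in\Q^\ast$ be periodic.
Then $v(Q(x))$ is even when $v(x)=0$, as above, and it equals $0$ or $6v(x)$ otherwise.
Moreover
	$$Q(z)=(z^3-z+1)^2+4z(z+1)$$
is positive on $\R$: the second term is negative only for $-1<z<0$, where it is at least $-1$ and the first term exceeds~$1$.
So $Q(x)$ is a square.
Poonen~\cite[Section~4]{poonen} proved that every affine rational point of $y^2=Q(x)$ has $x\in\{0,1,-1\}$.
Finally, the map sends $\{0,\infty\}$ into itself, and it cannot exchange $1$ and $-1$ because $Qh^2$ takes no negative values.
\end{proof}

We turn to the second kind of family.
Let
	$$f_t(z)=\gamma z^d+\sum_{i=1}^d c_i(t)z^{d-i}\in K[t][z^m],$$
where $\gamma\in K^\ast$ and the $c_i$ are not all constant.
Let $w>0$ be the largest of the numbers $(\deg c_i)/i$.
Let $\gamma_i$ be the coefficient of $t^{wi}$ in $c_i$, taken to be $0$ if $wi\notin\Z$.
The {\em leading form} of the family is
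	$$P(Z)=\gamma Z^d+\sum_{i=1}^d\gamma_iZ^{d-i}.$$
The family is {\em homogeneous} if $c_i=\gamma_it^{wi}$ for all~$i$.
In that case $f_t(sZ)=s^dP(Z)$, where $s$ is any determination of~$t^w$.
Let $\kappa$ be the least common multiple of the multiplicities of the roots of $P$, and put
	$$e=\frac{d-1}{\gcd(d-1,\kappa)}.$$
We call the family {\em admissible} if $P(0)\ne0$, if either $P$ is squarefree or the family is homogeneous, and if
\begin{equation}
\label{hyperbolic}
	(m-2)(e-1)>2.
\end{equation}
When all the roots of $P$ have the same multiplicity, $\kappa$ divides $d$, so $e=d-1$.
Then~\eqref{hyperbolic} says just that $m\ge3$ and $d\ge4$.

\begin{theorem}
\label{symperiodic}
If $f_t$ is admissible, then the number of periodic points of $f_t$ in $K$ is bounded independently of $t\in K$.
\end{theorem}

We may enlarge $K$, so assume that it contains the group $\mu_m$ of $m$th roots of unity and the roots of~$P$.
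The local computation will be needed over function fields too.
Let $E$ be a field containing $K$.
Call a discrete valuation $v:E^\ast\to\Z$ {\em allowed} if the coefficients of the $c_i$ are integral at $v$, and if $\gamma$, $\kappa$, the roots of $P$, and the differences of distinct roots of $P$ are units at~$v$.
We fix an extension of $v$ to $\overline E$.

\begin{prop}
\label{local}
Let $f_t$ be admissible, let $v$ be an allowed valuation of $E$, let $t\in E$, and let $x,y\in E$ be preperiodic for $f=f_t$.
\begin{enumerate}
\item Suppose $v(t)\ge0$.
Then $v(x)\ge0$ and $v(f(x)-f(y))\ge v(x^m-y^m)$.
If $x$ and $y$ are distinct and periodic, then $v(x-\zeta y)=0$ for every $\zeta\in\mu_m\setminus\{1\}$.
\item Suppose $v(t)<0$, and put $\rho=-w\,v(t)$.
Then $v(x)=-\rho$, and $f$ has a root $\alpha\in\overline E$ such that $v(x/\alpha-1)=(d-1)\rho/k_\alpha$, where $k_\alpha$ is the multiplicity of~$\alpha$.
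\item If $v(t)<0$ and $x\ne y$, then $v(y/x-1)$ is a nonnegative multiple of~$e$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $v(t)\ge0$.
Then $f$ is a polynomial in $z^m$ with integral coefficients and unit leading coefficient.
A point of negative valuation has an unbounded orbit, so $x$ and $y$ are integral, and
	$$v(f(x)-f(y))\ge v(x^m-y^m)=v(x-y)+\sum_{\zeta\ne1}v(x-\zeta y).$$
In particular the sequence $v(f^i(x)-f^i(y))$ is nondecreasing.
If $x$ and $y$ are distinct periodic points, this sequence is finite and periodic, hence constant, and every term of the last sum vanishes.
This proves~(1).

\medskip

Suppose $v(t)<0$, and let $s=t^w$, so that $v(s)=-\rho$.
The polynomial $s^{-d}f(sZ)$ has integral coefficients and the same reduction as $P$, and it equals $P$ in the homogeneous case.
Under either of our hypotheses it follows that
	$$f(z)=\gamma\prod_\alpha(z-\alpha)^{k_\alpha},\qquad k_\alpha\mid\kappa,\qquad v(\alpha)=v(\alpha-\alpha')=-\rho\quad(\alpha\ne\alpha').$$
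If $v(z)<-\rho$, then $v(f(z))=d\,v(z)$, and the orbit of $z$ is unbounded.
So $v(x)\ge-\rho$ and $v(f(x))\ge-\rho$.
If we had $v(x-\alpha)=-\rho$ for every $\alpha$, then $v(f(x))$ would be $-d\rho$.
Hence $v(x-\alpha)>-\rho$ for some root $\alpha$, necessarily unique, which we call the root of~$x$.
It follows that $v(x)=-\rho$; in particular $\rho\in\Z$.
The same applies to $f(x)$, so
	$$-\rho=v(f(x))=k_\alpha\,v(x/\alpha-1)-d\rho.$$
This proves~(2).

\medskip

Write $\delta(x,y)=v(y/x-1)\ge0$.
We claim that $\delta=\delta(x,y)$ is an integer multiple of $(d-1)\rho/\kappa$.
If $x$ and $y$ have different roots, then $\delta=0$.
If they have the same root $\alpha$, then $\delta\ge\sigma$, where $\sigma=(d-1)\rho/k_\alpha$, and the claim is clear if $\delta=\sigma$.
Suppose $\delta>\sigma$, and consider
	$$\frac{f(y)}{f(x)}=\prod_{\alpha'}\left(1+\frac{y-x}{x-\alpha'}\right)^{k_{\alpha'}}.$$
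The fraction $(y-x)/(x-\alpha')$ has valuation $\delta-\sigma>0$ when $\alpha'=\alpha$, and valuation $\delta$ otherwise.
Since $k_\alpha$ is a unit, we get $\delta(f(x),f(y))=\delta-\sigma$.
The claim follows by induction on the integer~$\delta$.
Thus $d-1$ divides $\kappa\delta$, and so $e$ divides~$\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{symperiodic}]
Let $S$ be the finite set of places of $K$ which are not allowed.
Neither $S$ nor the corresponding field $K'$ depends on~$t$.
Fix $t\in K$, and let $\Pi\subset K$ be the set of periodic points of~$f_t$.
Consider the numbers
\begin{equation}
\label{twisted}
	x-\zeta y,\qquad x,y\in\Pi,\quad x\ne y,\quad \zeta\in\mu_m\setminus\{1\}.
\end{equation}
They are nonzero, because $f_t(\zeta y)=f_t(y)\ne f_t(x)$.
Let $v\notin S$.
If $v(t)\ge0$, they are all units at $v$.
If $v(t)<0$, their valuations are all congruent to $-\rho$ modulo~$e$, by Proposition~\ref{local} applied to the preperiodic points $x$ and~$\zeta y$.
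Hence the ratio of any two of the numbers~\eqref{twisted} lies in $K(S,e)$.

Suppose that $e\ge4$.
By~\eqref{hyperbolic} we have $m\ge3$, so we can choose distinct $\zeta_1,\zeta_2\in\mu_m\setminus\{1\}$.
Fix distinct $y_1,y_2\in\Pi$; if there are none, we are done.
For any other $x\in\Pi$, both
	$$\xi=\frac{x-\zeta_1y_1}{\zeta_2y_2-\zeta_1y_1}\qquad\text{and}\qquad \xi-1=\frac{x-\zeta_2y_2}{\zeta_2y_2-\zeta_1y_1}$$
lie in $K(S,e)$.
Their $e$th roots give a $K'$-point on the Fermat curve $X^e-Y^e=1$, which has genus at least~$3$.
So $\xi$ lies in a finite set independent of $t$, $y_1$, and $y_2$.
Since $\xi$ determines $x$, this bounds~$\#\Pi$.

Otherwise, by~\eqref{hyperbolic}, either $e=3$ and $m\ge4$, or $e=2$ and $m\ge5$.
Apply Proposition~\ref{descent} with $B=\mu_m\setminus\{1\}$.
For distinct nonzero $x,y\in\Pi$, the ratio $x/y$ lies in~$\Lambda$.
If $(m-3)(e-1)>2$, then $\Lambda$ is finite and $\#\Pi\le\#\Lambda+2$.
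This leaves $(m,e)=(4,3)$ and $(m,e)=(5,2)$, which are treated in Section~\ref{surface}.
\end{proof}

\section{Preperiodic Points}
\label{preperiodic}

We first return to the set $\calF$ of maps $Rh^e$, with $R$ and $e$ as in~\eqref{Rhyp}.

\begin{theorem}
\label{powerpreperiodic}
There is a finite set $\Omega\subset K^\ast$, depending only on $K$, $R$, and~$e$, such that the following hold for every $f=Rh^e\in\calF$.
\begin{enumerate}
\item Every point of $\PrePer(f,K)$ whose orbit avoids $0$ and $\infty$ lies in~$\Omega$.
\item If every zero and pole of $h$ in $K^\ast$ is an $e$th power in $K$, then
	$$\PrePer(f,K)\subseteq\Omega\cup f^{-1}(\{0,\infty\}).$$
\end{enumerate}
\end{theorem}

\begin{proof}
Keep the notation of the proof of Theorem~\ref{powerperiodic}.
Choose a finite set $T\supseteq S$ outside which every element of the finite set $\Omega(S)$ is a unit, and let $\Omega=\Omega(T)$.
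Suppose that $y\in K^\ast$, that $n\ge1$, and that $x=f^n(y)$ lies in $K_1(T,e)$.
Applying~\eqref{backward} to $f^{n-1}(y),\dots,y$ in turn shows that $y\in\Omega$.

In~(1) we can choose $n$ so that $x$ is periodic.
Then $x\in\Omega(S)\subset K_1(T,e)$, as required.
In~(2) it remains to consider a point $y\notin f^{-1}(\{0,\infty\})$ whose orbit meets $\{0,\infty\}$.
Let $x=f^n(y)$ be the last point of the orbit in $K^\ast$.
Then $n\ge1$, and $x$ is a zero or pole of $R$ or of~$h$.
So $x$ is one of the $a_i$ or an $e$th power, and again $x\in K_1(T,e)$.
\end{proof}

\begin{cor}
\label{large}
For every $d\ge4$ there is a uniformly bounded family of maps of degree $d$ over $\Q$ with $d-3$ moduli.
More precisely, for each number field $K$ there is a constant $C(K)$, independent of $d$, such that all members of these families with parameter in $K$ satisfy
	$$d+4\le\#\PrePer(f,K)\le d+C(K).$$
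\end{cor}

\begin{proof}
Let $\ell=3$ if $d$ is even and $\ell=4$ if $d$ is odd, and let $p=(d-1-\ell)/2$.
Take $e=2$ and
	$$R(z)=z\,\frac{(z-1)\cdots(z-\ell)}{(z-\ell-1)\cdots(z-6)},\qquad
	h(z)=c\,\frac{\prod_{1\le i\le p}(z-b_i^2)}{\prod_{p<i\le d-4}(z-b_i^2)}.$$
Then~\eqref{Rhyp} holds, with $r=6$.
Let $U\subset\A^{d-3}$ be the open set of $(c,b_1,\dots,b_{d-4})$ such that $c\ne0$ and the $b_i^2$ are distinct from each other and from $0,1,\dots,6$.
On $U$, the numerator and denominator of $f=Rh^2$ are coprime, of degrees $d$ and $d-1$.
For a parameter in $U(K)$, the set $f^{-1}(\{0,\infty\})$ consists of $d+4$ points, all of them $K$-rational and preperiodic.
Only two functions $R$ occur as $d$ varies, so the inequalities follow from Theorem~\ref{powerpreperiodic}(2).

Every member of the family fixes $0$ and $\infty$ and sends $1$ to~$0$.
If $\phi$ is an automorphism of $\PP^1$ such that $\phi^{-1}\circ f\circ\phi$ is another member, then $\phi(0)$, $\phi(\infty)$, and $\phi(1)$ are preimages of fixed points of~$f$.
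Given $f$, this leaves finitely many possibilities for~$\phi$.
Each member arises from finitely many points of $U$, so $U\to M_d$ has finite fibers.
\end{proof}

For the rest of this section $f_t$ is an admissible family of polynomials, and we leave the fixed point $\infty$ out of account.

\begin{theorem}
\label{sympreperiodic}
Let $f_t$ be an admissible family over a number field~$K$.
\begin{enumerate}
\item The number of preperiodic points of $f_t$ in $K$ is bounded independently of $t\in K$.
\item Suppose that the family is homogeneous and that $d>3k+1$, where $k$ is the largest multiplicity of a root of~$P$.
Let $G$ be the finite group of $\zeta\in\Kbar^\ast$ with $P(\zeta Z)=P(Z)$.
Then for all but finitely many $t\in K$, the set of preperiodic points of $f_t$ in $K$ is either empty or of the form $(G\cap K)\beta$, where $\beta$ is a fixed point.
\end{enumerate}
\end{theorem}

\begin{cor}
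\label{examples}
Let $K$ be a number field and let $m\ge3$.
\begin{enumerate}
\item If $g\in K[z]$ and $m\deg g\ge4$, then $g(z^m)+t$ is uniformly bounded.
\item Let $F\in K[X,Y]$ be a power of a squarefree form, divisible by neither $X$ nor~$Y$.
If $m\deg F\ge4$, then $F(z^m,t)$ is uniformly bounded.
\item If in addition $F$ is squarefree and $\deg F\ge2$, then for all but finitely many $t\in K$ the polynomial $F(z^m,t)$ has no preperiodic point in~$K$.
\end{enumerate}
\end{cor}

\begin{proof}
In~(1) the leading form is $\gamma Z^d+1$.
In~(2) the family is homogeneous with leading form $F(Z^m,1)$.
Both families are admissible, with $e=d-1$, so Theorem~\ref{sympreperiodic}(1) applies over every finite extension of~$K$.

In~(3) we have $k=1$ and $d\ge6$.
By Theorem~\ref{sympreperiodic}(2), it is enough to show that only finitely many $t\in K^\ast$ admit a fixed point $\beta\in K$.
Such a $\beta$ is nonzero, and $(X,Y)=(t/\beta^m,1/\beta)$ is a point on the curve $Y^{d-1}=F(1,X)$ which determines~$t$.
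Since $\deg F$ divides $d$, it is prime to $d-1$, and the curve has genus $(d-2)(\deg F-1)/2\ge2$.
\end{proof}

Before proving the theorem we bound from below the genus of a curve carrying a long tail.
Let $E$ be the function field of a curve of genus $g_E$ over $\Kbar$, and let $t\in E$ be nonconstant.
Every place of $E/\Kbar$ is allowed.
Let $\Sigma$ be the set of poles of $t$, put $\rho_v=-w\,v(t)$ for $v\in\Sigma$, and let $H=\sum_{v\in\Sigma}\rho_v>0$.
By Proposition~\ref{local}, every preperiodic point of $f_t$ in $E$ has polar divisor $\sum_{v\in\Sigma}\rho_v\,v$.
Consequently, for two such points $x$ and~$y$,
\begin{equation}
\label{degree}
	\deg(y/x)\le H,\qquad\text{and}\qquad\sum_{v\notin\Sigma}v(x-y)\le H\quad\text{if }x\ne y.
\end{equation}

\begin{prop}
\label{tails}
Let $n\ge1$, and suppose that $y\in E$ has preperiod $2n+2$ under $f=f_t$ and enters a cycle whose length divides~$n$.
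Then $g_E\ge2$.
\end{prop}

\begin{proof}
Let $\beta$ be the point of the cycle with $f^{2n+2}(\beta)=f^{2n+2}(y)$, and put
	$$z_i=f^{1+in}(y)-f(\beta).$$
Then $z_0$, $z_1$, and $z_2$ are nonzero, while $z_3=0$.
Write
	$$f^n(f(\beta)+z)-f(\beta)=z\,(\lambda+z\,q(z)),$$
so that $z_{i+1}=z_i(\lambda+z_iq(z_i))$.
At a place $v\notin\Sigma$, the $z_i$, the multiplier $\lambda$, and the coefficients of $q$ are integral.
Since $\lambda=-z_2q(z_2)$, we have
	$$v(\lambda)\ge v(z_2)\ge v(z_1)\ge v(z_0)\ge0.$$
It follows that $v(z_1)\ge2v(z_0)$ and $v(z_2)\ge2v(z_1)$.
By Proposition~\ref{local}(1) and~\eqref{degree},
\begin{equation}
\label{quarter}
	\sum_{v\notin\Sigma}v(y^m-\beta^m)\le\sum_{v\notin\Sigma}v(z_0)\le\frac14\sum_{v\notin\Sigma}v(z_2)\le\frac H4.
\end{equation}

Let $u=y/\beta$.
The function $y^m-\beta^m$ is nonzero, because $z_0\ne0$, and its divisor has degree~$0$.
So~\eqref{quarter} gives
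	$$\sum_{v\in\Sigma}\,\sum_{\zeta\in\mu_m}v(u-\zeta)=mH+\sum_{v\in\Sigma}v(y^m-\beta^m)\ge\left(m-\frac14\right)H.$$
In particular $u$ is nonconstant.
By Proposition~\ref{local}(3), applied to $\zeta\beta$ and $y$, each term $v(u-\zeta)$ on the left is a nonnegative multiple of~$e$.
A nonzero term is the ramification index of $u$ at $v$, and so contributes at least $(1-1/e)\,v(u-\zeta)$ to the ramification divisor.
By the Riemann--Hurwitz formula and~\eqref{degree},
	$$2g_E-2\ge-2H+\left(1-\frac1e\right)\left(m-\frac14\right)H
	=\frac He\left(\left(m-\frac94\right)(e-1)-2\right).$$
Since $m\ge3$, condition~\eqref{hyperbolic} gives $(m-\frac94)(e-1)\ge\frac34(m-2)(e-1)\ge\frac94$.
Hence $2g_E-2>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sympreperiodic}]
By Theorem~\ref{symperiodic}, there is an $N$ such that no $f_t$ with $t\in K$ has more than $N$ periodic points in~$K$.
Let $n\le N$ and $L=2n+2$.
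If $y\in K$ has preperiod $L$ and enters an $n$-cycle of $f_t$, then $(t,y)$ lies on the plane curve
	$$f_t^{L+n}(y)=f_t^L(y),$$
but not on the curve $f_t^{L+n-1}(y)=f_t^{L-1}(y)$.
The first curve is finite over the $t$-line.
In the function field of any of its geometric components through our point, $t$ is nonconstant and $y$ has preperiod exactly~$L$.
By Proposition~\ref{tails} such a component has geometric genus at least~$2$, so it contains finitely many $K$-points.

Thus for all but finitely many $t\in K$, every preperiodic point in $K$ has preperiod at most $2N+1$, and there are at most $Nd^{2N+1}$ such points.
Northcott's theorem takes care of the remaining values of~$t$.
This proves~(1).

\medskip

The argument for~(2) is a function field version of the $abc$ arguments used for $z^d+t$ in~\cite{looper1} and~\cite{panraksa}.
By~(1), there are $L\ge0$ and $n\ge1$ such that $f_t^{L+n}(x)=f_t^L(x)$ whenever $t\in K$ and $x\in K$ is preperiodic for~$f_t$.
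Suppose that for infinitely many $t\in K$ there are preperiodic points $x,y\in K$ with $y\notin Gx$.
The triples $(t,x,y)$ lie on a curve in $\A^3$ which is finite over the $t$-line.
Some geometric component contains infinitely many of them, and its function field $E$ has $g_E\le1$ by Faltings' theorem.
In $E$, the function $t$ is nonconstant, $x$ and $y$ are preperiodic for $f=f_t$, and $y\notin Gx$.

We claim that the ratio $u$ of any two preperiodic points in $E$ is constant.
The roots of $f$ are $s=t^w$ times the roots of $P$, so their ratios are constant.
By Proposition~\ref{local}(2), for each $v\in\Sigma$ there is therefore a constant $u_v$ with
	$$v(u-u_v)\ge(d-1)\rho_v/k>3\rho_v.$$
Each $\rho_v$ is a positive integer.
If $u$ were nonconstant, the Riemann--Hurwitz formula and~\eqref{degree} would give
	$$2g_E-2>-2H+\sum_{v\in\Sigma}(3\rho_v-1)\ge0,$$
which is impossible.
This proves the claim.

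Put $X=x/s\in\overline E$.
The ratio $f(x)/x=s^{d-1}P(X)/X$ is a nonzero constant and $s$ is transcendental over $\Kbar$, so $X$ is transcendental as well.
The constants $u=y/x$ and $u'=f(y)/f(x)$ satisfy $P(uX)=u'P(X)$, and hence $P(uZ)=u'P(Z)$ identically.
Since $P(0)\ne0$, we get $u'=1$ and $u\in G$, a contradiction.

So for all but finitely many $t\in K$, the preperiodic points in $K$ lie in a single $G$-orbit, on which $f_t$ is constant.
If there are any, their common image $\beta$ is one of them, and so is fixed.
They are then exactly the points of $(G\cap K)\beta$.
\end{proof}

\section{Rational points on a surface in $C^3$}
\label{surface}

It remains to prove Theorem~\ref{symperiodic} when $(m,e)$ is $(4,3)$ or $(5,2)$.
Let $B=\mu_m\setminus\{1\}$, and let $u:C\to\PP^1$ be the map given by Proposition~\ref{descent}.
In both cases $C$ has genus~$1$ and a $K'$-point, so we may regard it as an elliptic curve over~$K'$.
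We have seen that $x/y\in u(C(K'))$ whenever $x$ and $y$ are distinct nonzero elements of~$\Pi$.
Since $C(K')$ may be infinite, we use three periodic points at a time.

Let $V\subset C^3$ be the Zariski closure of
	$$\{\,(p_1,p_2,q) : u(q)\ne0,\infty,\ \ u(p_1)=u(q)\,u(p_2)\,\},$$
where nonzero scalars act on $\PP^1$ in the usual way.
If $b=u(q)$ is neither $0$ nor $\infty$, then the fiber of $V$ above $q$ is the curve
	$$V_q=\{\,(p_1,p_2)\in C^2 : u(p_1)=b\,u(p_2)\,\}.$$

\begin{prop}
\label{fibers}
There is a constant $M$ such that $\#V_q(K')\le M$ for every $q\in C(K')$ with $u(q)\ne0,1,\infty$.
\end{prop}

\begin{proof}
We first check that $V_q$ contains no translate $\Gamma$ of an elliptic curve.
The two projections $\pi_1,\pi_2:\Gamma\to C$ would be nonconstant, since $u$ is finite, and hence unramified.
The map $u\circ\pi_1=b\,(u\circ\pi_2)$ would then have branch locus $B$ and also $bB$.
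The elements of $B$ have sum $-1$, so $B=bB$ forces $b=1$, which we have excluded.

Faltings~\cite{faltings2} proved that if $V$ is a closed subvariety of an abelian variety over a number field $K'$, then $V(K')$ lies in a finite union of translates of abelian subvarieties, each contained in~$V$.
Let $W_1,\dots,W_N$ be such translates for our~$V$.
The nonempty fibers of the third projection $W_i\to C$ are translates of a single algebraic subgroup $G_i$ of~$C^2$.
By the previous paragraph, $G_i$ is finite if $W_i$ has a point above~$q$.
So we may take $M$ to be the sum of the orders of those $G_i$ which are finite.
\end{proof}

The constant $M$ does not depend on~$t$.
Suppose that $\Pi$ contains distinct nonzero points $y_1$ and $y_2$, and choose $q\in C(K')$ with $u(q)=y_2/y_1$.
For each $x\in\Pi\setminus\{0,y_1,y_2\}$ there are $p_1,p_2\in C(K')$ with $u(p_1)=x/y_1$ and $u(p_2)=x/y_2$.
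The point $(p_1,p_2)$ lies in $V_q(K')$ and determines~$x$.
Hence $\#\Pi\le M+3$, and the proof of Theorem~\ref{symperiodic} is finished.

\begin{thebibliography}{99}

\bibitem{benedettounits}
R.~L. Benedetto, An elementary product identity in polynomial dynamics, {\em Amer. Math. Monthly} {\bf 108} (2001), 860--864.

\bibitem{benedetto}
R.~L. Benedetto, Preperiodic points of polynomials over global fields, {\em J. Reine Angew. Math.} {\bf 608} (2007), 123--153.

\bibitem{dg}
H.~Darmon and A.~Granville, On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$, {\em Bull. London Math. Soc.} {\bf 27} (1995), 513--543.

\bibitem{dp}
J.~R. Doyle and B.~Poonen, Gonality of dynatomic curves and strong uniform boundedness of preperiodic points, {\em Compos. Math.} {\bf 156} (2020), 733--743.

\bibitem{faltings1}
G.~Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, {\em Invent. Math.} {\bf 73} (1983), 349--366.

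\bibitem{faltings2}
G.~Faltings, The general case of S.~Lang's conjecture, in {\em Barsotti Symposium in Algebraic Geometry}, Academic Press, 1994, 175--182.

\bibitem{ingram}
P.~Ingram, Canonical heights and preperiodic points for certain weighted homogeneous families of polynomials, {\em Int. Math. Res. Not.} (2019), 4859--4879.

\bibitem{is}
P.~Ingram and J.~H. Silverman, Primitive divisors in arithmetic dynamics, {\em Math. Proc. Cambridge Philos. Soc.} {\bf 146} (2009), 289--302.

\bibitem{lmt}
A.~Levy, M.~Manes, and B.~Thompson, Uniform bounds for preperiodic points in families of twists, {\em Proc. Amer. Math. Soc.} {\bf 142} (2014), 3075--3088.

\bibitem{looper1}
N.~R. Looper, Dynamical uniform boundedness and the $abc$-conjecture, {\em Invent. Math.} {\bf 225} (2021), 1--44.

\bibitem{looper2}
N.~R. Looper, The uniform boundedness and dynamical Lang conjectures for polynomials, arXiv:2105.05240.

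\bibitem{merel}
L.~Merel, Bornes pour la torsion des courbes elliptiques sur les corps de nombres, {\em Invent. Math.} {\bf 124} (1996), 437--449.

\bibitem{ms94}
P.~Morton and J.~H. Silverman, Rational periodic points of rational functions, {\em Internat. Math. Res. Notices} (1994), 97--110.

\bibitem{ms95}
P.~Morton and J.~H. Silverman, Periodic points, multiplicities, and dynamical units, {\em J. Reine Angew. Math.} {\bf 461} (1995), 81--122.

\bibitem{northcott}
D.~G. Northcott, Periodic points on an algebraic variety, {\em Ann. of Math.} {\bf 51} (1950), 167--177.

\bibitem{panraksa}
C.~Panraksa, Rational periodic points of $x^d+c$ and Fermat--Catalan equations, {\em Int. J. Number Theory} {\bf 18} (2022).

\bibitem{poonen}
B.~Poonen, The classification of rational preperiodic points of quadratic polynomials over $\Q$: a refined conjecture, {\em Math. Z.} {\bf 228} (1998), 11--29.

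\bibitem{zhang}
R.~Zhang, Dynamical uniform boundedness for unicritical polynomials, arXiv:2609.13431.

\end{thebibliography}

\end{document}
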